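\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand\X{\mathbf X}
\newcommand\R{\mathbb R}
\newcommand\D{\mathbb D}
\newcommand\PP{\mathbf P}
\newcommand\E{\mathbf E}
\newcommand\F{\mathcal F}
\newcommand\G{\mathcal G}
\newcommand\A{\mathcal A}
\newcommand\NN{\mathcal N}
\newcommand\LL{\mathcal L}
\newcommand\RR{\mathcal R}

\title{The Remainder in the Asymptotic Expansion of Ergodic Integrals of Translation Flows.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We find the exact order of the remainder in Bufetov's expansion of ergodic integrals, for every flat surface and almost every direction. In the absence of zero Lyapunov exponents, the remainder is $O(\log T\,\psi(\log\log T))$ if and only if $\sum 1/\psi(n)<\infty$. In their presence, it has order $\log^2T$.
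\end{abstract}

\tableofcontents

\section{Introduction.}

\subsection{Outline of the main results.}

Building on work of Zorich \cite{Z} and Forni \cite{F2}, Bufetov \cite[Theorem 1]{B} proved that the ergodic integrals of a generic translation flow agree with a finite-dimensional family of cocycles up to an error $O(T^\varepsilon)$, for every $\varepsilon>0$. We show that the error is logarithmic and determine its order.

For the Masur--Veech measure, for instance, the error is
$$O\big(\log T\,(\log\log T)^{1+\varepsilon}\big),$$
and this fails for $\varepsilon=0$, even for Lipschitz functions. The precise criterion is the one that Khinchin \cite{Kh} found for the discrepancy of circle rotations. Theorem \ref{main} treats an arbitrary individual surface, and Theorem \ref{cocycles} is its translation into the language of \cite{B}.

\subsection{Approximation of weakly Lipschitz functions.}

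Let $\X=(M,\omega)$ be an abelian differential of area one and genus $\rho\ge2$, with zero set $\Sigma$. Write $\omega=dx+i\,dy$ and $H^1=H^1(M,\R)$. A \emph{vertical arc} is an orbit segment of the vertical flow $h_t^+$. An \emph{admissible rectangle} is an embedded closed rectangle in $M\setminus\Sigma$ with horizontal and vertical sides. As in \cite{B}, the space $Lip_w^+(\X)$ consists of the bounded Borel functions for which
$$C_f=\sup_{\Pi\ \rm admissible}\Big|\int_{\partial\Pi}f\,dy\Big|<\infty,$$
with the norm $\|f\|=\sup|f|+C_f$. It contains Lipschitz functions and indicators of admissible rectangles.

Let $\eta(v)$ be the harmonic form in the class $v\in H^1$. The \emph{remainder} of a bounded linear map $\Xi:Lip_w^+(\X)\to H^1$ is
\begin{equation}\label{rem}
\RR(T)=\sup_{\|f\|\le1}\ \sup_{\gamma}\Big|\int_\gamma f\,dy-\int_\gamma\eta(\Xi f)\Big|,
\end{equation}
where $\gamma$ runs over vertical arcs of length at most $T$. We call $\Xi$ \emph{approximating} if $\RR(T)=O(T^\varepsilon)$ for all $\varepsilon>0$.

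The $SL(2,\R)$-orbit closure of $\X$ carries a canonical invariant probability measure \cite{EM,EMM}. By the \emph{exponents of $\X$} we mean the Lyapunov exponents of the Kontsevich--Zorich cocycle on $H^1$ for this measure.

\begin{theorem}\label{main}
Let $\X$ be any abelian differential, and let $\psi$ be a positive nondecreasing function. For almost every $\theta$, the differential $e^{i\theta}\X$ admits an approximating map, and every such map has the following properties as $T\to\infty$.
\begin{enumerate}
\item If all exponents of $\X$ are nonzero and $\sum1/\psi(n)<\infty$, then
$$\RR(T)=o\big(\log T\,\psi(\log\log T)\big).$$
\item If $\sum1/\psi(n)=\infty$, then
$$\limsup\frac{\RR(T)}{\log T\,\psi(\log\log T)}=\infty.$$
This remains true with a single suitable Lipschitz function $f$ in \eqref{rem}.
\item If zero is an exponent of $\X$, then $\RR(T)\asymp\log^2T$.
\end{enumerate}
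\end{theorem}

Both cases occur. The Masur--Veech measures have no zero exponents \cite{F2}, and the situations in which zero exponents appear are described in \cite{Fi}.

\subsection{Approximation by H\"older cocycles.}

Let $\Phi_f^+(x,t)$ be the holonomy-invariant H\"older cocycle assigned to $f$ in \cite{B}.

\begin{theorem}\label{cocycles}
Let $\mathbb P$ be an ergodic $SL(2,\R)$-invariant probability measure on a stratum, and let $\psi$ be positive and nondecreasing. For $\mathbb P$-almost every $\X$, statements 1--3 of Theorem \ref{main} hold, with the exponents of $\mathbb P$, for
$$\RR(T)=\sup_{\|f\|\le1}\ \sup_{x,\ t\le T}\Big|\int_0^tf(h_\tau^+x)\,d\tau-\Phi_f^+(x,t)\Big|.$$
\end{theorem}

{\bf Remark.} The bound $O(T^\varepsilon)$ of \cite{B} also covers measures invariant only under the Teichm\"uller flow ${\bf g}_s$. We make no claim about those.

\subsection{Earlier work and the scheme of the proof.}

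For generic flows and functions of this regularity, the best bound we know of is the subpolynomial one of \cite{B}. For interval exchanges, compare Marmi, Moussa and Yoccoz \cite{MMY}. Chaika and Eskin \cite{CE} suggested that Bufetov's theorem should extend to every surface. Conze and Fr\k{a}czek \cite{CF} obtained powers of the logarithm for interval exchanges of periodic type, which form a null set. For Masur--Veech generic flows and $C^{1+\varepsilon}$ functions the remainder is bounded \cite{F1,MMY,B}; see \cite{FU} for locally Hamiltonian flows. By statement 2, boundedness fails at Lipschitz regularity.

Section 2 bounds the remainder by a sum along a Teichm\"uller ray. It follows the correction scheme of \cite{MMY,B} and uses the variation of harmonic forms, as in \cite{F2}. The difficulty is that the terms of this sum are large both in the cusp and where the Oseledets subspaces nearly meet.

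Section 3 shows that both effects have tails of order $1/t$, like the partial quotients of a continued fraction. For the second effect, the reason is that the period matrix is holomorphic with positive imaginary part. Such functions are used similarly in Kotani theory \cite{KS}, in the fractional moment method \cite{AM}, and in \cite{F1}. Section 4 proves the corresponding law of large numbers, and Section 5 completes the proofs.

\section{The Preparatory Approximation Estimate.}

Implied constants in this section depend only on the genus, unless stated otherwise.

\subsection{Cylinders and squares.}

Let $\delta$ be the length of the shortest saddle connection. Cylinders are open and maximal. A cylinder $C$ has circumference $w_C$, modulus $m_C$ and height $m_Cw_C$. If two distinct cylinders meet, the circumference of each is at least the height of the other, so $m_Cm_{C'}\le1$. Hence cylinders of modulus greater than $1$ are disjoint, and there are at most $3\rho-3$ of them. Call $C$ \emph{long} if $m_C>10$, and set
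$$\Lambda=2+|\log\delta|,\qquad m=\max(1,\max_Cm_C),$$
$$K=\Lambda+\sum_{C,C'\ \rm long}\min(m_C,m_{C'})^{1/2}\,|\sin\angle(C,C')|.$$
Then $K\lesssim\Lambda+\sqrt m$ and $m\lesssim\delta^{-2}$. These quantities are rotation invariant and change by bounded factors under bounded elements of $SL(2,\R)$.

For long $C$, let $C^\circ$ be the part of $C$ at distance more than $2w_C$ from $\partial C$. Put $M^\circ=M\setminus\bigcup C^\circ$. Let $r(p)$ be the distance from $p$ to $\Sigma$, and $\iota(p)$ the radius of the largest embedded Euclidean disc centred at $p$. If $\iota(p)<r(p)/2$, then $p$ lies in a cylinder with $w_C=2\iota(p)$, at distance at least $r(p)-w_C$ from its boundary. Thus $\iota\asymp r$ on $M^\circ$, while $\iota=w_C/2$ on $C^\circ$.

Fix a finite Whitney cover of $M$ by closed squares with horizontal and vertical sides. It consists of the squares of side $\delta/10$ with a vertex at a zero, and of squares of side $\iota(p)/10$ centred at points $p$ outside these, chosen so that each square meets boundedly many others. Since the area of $\{r\le t\}$ is $O(\min(t^2,1))$, the number of squares meeting $M^\circ$ is
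$$\lesssim\int_M\max(r,\delta)^{-2}\lesssim\Lambda.$$
The total number of squares is $O(\Lambda+m)$. For a $1$-form $\beta$ put
$$\NN_Q(\beta)=\int_Q\Big(\frac{|\beta|}{{\rm side}(Q)}+|\nabla\beta|\Big),\qquad\NN(\beta)=\sum_Q\NN_Q(\beta).$$
The integral of $|\beta|$ over a horizontal or vertical segment in $Q$ is at most $\NN_Q(\beta)$.

Call a curve in $M\setminus\Sigma$ \emph{tame} if it consists of horizontal and vertical segments, each contained in a square, with boundedly many meeting any one square. Following a chain of distinct squares, we can join any two points of $M\setminus\Sigma$ by a tame curve. For tame $\pi$,
\begin{equation}\label{tame}
\int_\pi|\beta|\lesssim\NN(\beta).
\end{equation}
A curve that is tame for ${\bf g}_1\X$ is tame for $\X$ with a larger constant, because in both covers the squares at $p$ have size comparable to $\max(\iota(p),\delta)$.

\subsection{The variation of harmonic forms.}

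Let $\eta_s(v)$ be the harmonic representative of $v$ on ${\bf g}_s\X$, and let $\|v\|_s$ be its $L^2$-norm, the Hodge norm. The form $\eta_s(v)=a\,dx+b\,dy$ minimizes $\int(e^{-2s}a^2+e^{2s}b^2)$ among closed $L^2$-forms in its class. Hence it is smooth in $s$, its derivative is exact, and $\|v\|_s\le e^{|s|}\|v\|_0$.

\begin{lemma}\label{harm}
Let $\|v\|_0=1$, $\eta=\eta_0(v)$ and $du=\partial_s\eta_s(v)|_{s=0}$. Then $\NN_Q(\eta)\lesssim1$ for every $Q$, and
$$\NN(\eta)\lesssim\Lambda+\sqrt m,\qquad\NN(du)\lesssim K.$$
\end{lemma}

\begin{proof}
Let $S(a\,dx+b\,dy)=a\,dx-b\,dy$. Differentiating the Euler--Lagrange equation gives
\begin{equation}\label{EL}
\langle du,d\varphi\rangle=2\langle\eta,S\,d\varphi\rangle
\end{equation}
for all $\varphi$ of finite energy. In particular, $\|du\|_{L^2}\le2$. Write $\eta=\Re(\phi\,d\zeta)$, where $\zeta=x+iy$ and $\phi$ is holomorphic off $\Sigma$. By \eqref{EL}, $\Delta u=4\Re\phi'$, so $u-\Re(\bar\zeta\phi)$ is locally harmonic.

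Let $\beta$ be $\eta$ or $du$. Its coefficients are biharmonic, so interior estimates give $\NN_Q(\beta)\lesssim1$ for squares away from $\Sigma$. At a zero of order $k$, taken as the origin, expand $\phi\,d\zeta$ and $u-\Re(\bar\zeta\phi)$ in the coordinate $\zeta^{1/(k+1)}$. This gives $|\beta|+r|\nabla\beta|\lesssim r^{-1}(r/\delta)^{1/(k+1)}$ for $r\le\delta/4$. So $\NN_Q(\beta)\lesssim1$ for all $Q$. Consequently, the squares meeting $M^\circ$ contribute $O(\Lambda)$ to $\NN(\beta)$, and $u$ has oscillation $O(\Lambda)$ on each component of $M^\circ$.

In a long cylinder, expand $\beta$ in a Fourier series along the closed geodesics. The nonzero modes decay exponentially in ${\rm dist}(\cdot,\partial C)/w_C$ and contribute $O(1)$ on $C^\circ$. The zero mode of $\eta$ is a constant form of $L^2$-norm at most one, and it contributes $O(\sqrt{m_C})$. This proves the bound for $\NN(\eta)$.

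Since $\phi'$ has zero mean on closed geodesics, the mean of $u$ is an affine function of the height. So the zero mode of $du$ contributes $O(|\Delta_C|)$, where $\Delta_C$ is the difference of the means of $u$ at the two ends of $C^\circ$. It remains to show that the values of $u$ on any two components $M_1,M_2$ of $M^\circ$ differ by $O(K)$.

Consider the electrical network whose vertices are the components of $M^\circ$ and whose edges are the $C^\circ$, with resistances equal to their moduli. Let $I_C$ be the unit current between $M_1$ and $M_2$, so that $|I_C|\le1$. Extend its potential to a function $\varphi$ on $M$ that is constant on the components and affine on each $C^\circ$. By Kirchhoff's law,
$$\langle du,d\varphi\rangle=\sum_CI_C\Delta_C=u|_{M_2}-u|_{M_1}+O(\Lambda).$$
Let $C_1$ have the largest modulus. Choose a constant rotation $O=\cos\vartheta+\sin\vartheta\,*$ that agrees with $S$ on the conormal of $C_1$. Since $\eta$ is closed and coclosed, $\langle\eta,O\,d\varphi\rangle=0$. On $C^\circ$ we have $|(S-O)d\varphi|\le2|\sin\angle(C,C_1)||d\varphi|$, and the energy of $\varphi$ there is at most $m_C$. Now \eqref{EL} gives
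$$|\langle du,d\varphi\rangle|\le4\Big(\sum_Cm_C\sin^2\angle(C,C_1)\Big)^{1/2}\lesssim K.\qedhere$$
\end{proof}

\subsection{Integration of weakly Lipschitz functions.}

Assume for the rest of the section that $\X$ has no vertical saddle connections, so that its vertical flow is minimal. Write $\alpha=f\,dy$. The condition $C_f\le1$ is a property of the form $\alpha$ that is unaffected by ${\bf g}_s$.

\begin{lemma}\label{stokes}
Let $C_f\le1$. Let $\beta$ be a closed $L^2$-form, smooth off $\Sigma$, with $\NN(\beta)<\infty$. If $\beta$ is exact, then $|\int_M\alpha\wedge\beta|\lesssim\NN(\beta)$. If $\beta$ is Poincar\'e dual to a tame closed curve $\sigma$, then
$$\Big|\int_\sigma\alpha-\int_M\alpha\wedge\beta\Big|\lesssim\NN(\beta)+\Lambda+m.$$
\end{lemma}

\begin{proof}
If $\partial_xF$ is a finite measure, let $\LL(F)$ be the integral of $f$ against it. We must bound $\LL(F)$, where $F$ is a primitive of $\beta$, having unit jumps across $\sigma$ in the second case.

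First, if a region $\Omega$ is bounded by $n$ horizontal and vertical segments, then
\begin{equation}\label{poly}
|\LL(1_\Omega)|\lesssim n.
\end{equation}
Indeed, we may assume $n\ge1$. Remove tiny polygons around the zeros. This adds $O(n)$ sides and changes $\LL$ arbitrarily little, since $f$ is bounded. From each corner, cut vertically into the region until the boundary is reached, as it must be by minimality. We obtain $O(n)$ flow boxes, each a union of four admissible rectangles, and \eqref{poly} follows.

Put $\epsilon_Q=\NN_Q(\beta)$ in the first case and $\epsilon_Q=\NN_Q(\beta)+1$ in the second. On a square $Q$, a primitive $G$ of $\beta$ satisfies
$$G(x,y)=G(x_0,y_0)+\int_{x_0}^xG_x(\cdot,y_0)+\int_{y_0}^yG_y(x_0,\cdot)+\int_{x_0}^x\!\int_{y_0}^yG_{xy}.$$
The jumps across $\sigma$ add a bounded combination of indicators of rectangles. So, for a constant $F_Q$, the function $F-F_Q$ on $Q$ is an integral of indicators of subrectangles against a measure of mass $O(\epsilon_Q)$. In particular, $|F_Q-F_{Q'}|\lesssim\epsilon_Q+\epsilon_{Q'}$ when $Q$ meets $Q'$.

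Order the squares, and let $Q^\flat$ be $Q$ minus its predecessors. It has boundedly many sides, so $|\LL((F-F_Q)1_{Q^\flat})|\lesssim\epsilon_Q$ by \eqref{poly}. Next, the level set $\{\sum F_Q1_{Q^\flat}>t\}$ has $O(n_t)$ sides, where $n_t$ counts intersecting pairs of squares with $F_Q\le t<F_{Q'}$. Integrating \eqref{poly} in $t$, we get
$$\Big|\LL\Big(\sum F_Q1_{Q^\flat}\Big)\Big|\lesssim\int n_t\,dt\lesssim\sum\epsilon_Q.$$
Thus $|\LL(F)|\lesssim\sum\epsilon_Q$, as claimed.
\end{proof}

\subsection{Decomposition of a vertical arc.}

A subscript $n$ refers to the surface ${\bf g}_n\X$.

\begin{proposition}\label{prep}
There are classes $v_n\in H^1$, linear in $f$, with the following properties when $\|f\|\le1$. First,
$$\|v_0\|_0\lesssim1,\qquad\|v_{n+1}-v_n\|_n\lesssim K_n.$$
Second, for every $v\in H^1$, every $N$ and every vertical arc $\gamma$ of length at most $e^N\delta_N$,
$$\Big|\int_\gamma\alpha-\int_\gamma\eta_0(v)\Big|\lesssim\sum_{n=0}^N\big(\Lambda_n^2+m_n+K_n\|v_n-v\|_n\big),$$
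with a constant depending on $\X$.
\end{proposition}

\begin{proof}
Define $v_s$ by requiring $\int v_s\wedge v'=\int\alpha\wedge\eta_s(v')$ for all $v'\in H^1$. The bound for $v_0$ is clear. The bound for the increments follows by differentiating in $s$ and applying Lemmas \ref{harm} and \ref{stokes}.

For $n<N$, join the endpoints of $\gamma$ by a curve $\pi_n$ that is tame at time $n$. Put $\pi_N=\gamma$; at time $N$ this arc is tame and meets boundedly many squares. Define functionals $b_n(v')=\int_{\pi_n}\eta_n(v')$. By \eqref{tame} and Lemma \ref{harm},
$$\|b_n\|_n\lesssim\Lambda_n+\sqrt{m_n},\qquad\|b_N\|_N\lesssim1.$$
The closed curve $\sigma_n=\pi_{n+1}-\pi_n$ is tame at time $n$, so its class also has norm $O(\Lambda_n+\sqrt{m_n})$. Applying Lemma \ref{stokes} to the harmonic form dual to it, we get
$$\int_{\sigma_n}\alpha=\langle\sigma_n,v_n\rangle+O(\Lambda_n^2+m_n).$$
Since $\gamma=\pi_0+\sum\sigma_n$, and $\pi_0$ contributes $O(1+\|v_0-v\|_0)$, it remains to bound $\sum\langle\sigma_n,v_n-v\rangle$.

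As a functional on $H^1$, we have $\sigma_n=b_{n+1}-b_n-d_n$, where
$$d_n(v')=\int_{\pi_{n+1}}\big(\eta_{n+1}(v')-\eta_n(v')\big).$$
By \eqref{tame} and Lemma \ref{harm}, $\|d_n\|_n\lesssim K_n$. Summation by parts turns our sum into
$$b_N(v_N-v)-b_0(v_0-v)-\sum_{n<N}b_{n+1}(v_{n+1}-v_n)-\sum_{n<N}d_n(v_n-v).$$
All terms have the required size, because $K_n(\Lambda_n+\sqrt{m_n})\lesssim\Lambda_n^2+m_n$.
\end{proof}

\section{Harmonic Functions on the Teichm\"uller Disc.}

Now $\X$ is arbitrary. Constants may depend on it, and $c>0$ denotes a small constant that may change from line to line. Let $\D$ be the Teichm\"uller disc of $\X$, with centre $o$ and the hyperbolic metric in which $s\mapsto{\bf g}_se^{i\theta}\X$ are unit speed rays. Write $\|\cdot\|_z$ for the Hodge norm at $z\in\D$, and $\A_tF(z)$ for the mean of $F$ over the circle of radius $t$ about $z$.

\subsection{Rigid subspaces.}

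Let $L\subset H^1$ be Lagrangian, and choose symplectic coordinates $(a,b)\in\R^\rho\times\R^\rho$ with $L=\{b=0\}$. The period matrix $Z(z)$ in these coordinates is symmetric and holomorphic on $\D$, the matrix $Y=\Im Z$ is positive definite, and
\begin{equation}\label{hodge}
\|(a,b)\|_z^2=b^tYb+(a-\Re Z\,b)^tY^{-1}(a-\Re Z\,b).
\end{equation}

Let $\perp$ denote the symplectic complement. Call an isotropic subspace $U$ \emph{rigid} if the norm induced on $U^\perp/U$ does not depend on $z$. Lagrangian subspaces are trivially rigid. \emph{Fix a rigid subspace $U$ of least dimension.}

\begin{lemma}\label{rigid}
For $v\notin U^\perp$, let $F(z)$ be the norm of $v$ in $H^1/U^\perp$ at $z$. Then $F^2$ and $F$ are superharmonic, and $\A_tF<F$ for all $t>0$.
\end{lemma}

\begin{proof}
Choose $L\supset U$, and regard $B=U^\perp/L$ as a subspace of the $b$-space. The norm on $U^\perp/U$ is given by \eqref{hodge} with the bilinear form $Z$ restricted to $B$. A holomorphic function with constant imaginary part is constant. So a subspace of $L$ is rigid if and only if $Y$ is constant on the corresponding $B$.

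The function $F^2=\min\{b^tYb:b\in v+B\}$ is a minimum of harmonic functions. Hence it is superharmonic, and so is $F$. If $b$ is the minimizer at $z$, then
$$\A_tF(z)\le\A_t\sqrt{b^tYb}\,(z)\le F(z).$$
Suppose equality holds. Then on the circle $b^tYb$ is constant and $b$ remains the minimizer, that is, $b^tYb'=0$ for $b'\in B$. By harmonicity, both identities hold on all of $\D$. So $Y$ is constant on $B+\R b$, which contradicts the minimality of $U$.
\end{proof}

In the connected component of the stratum containing $\X$, let $\mathcal Z$ be the set of surfaces that have a rigid subspace of dimension less than $\dim U$. It is $SL(2,\R)$-invariant, it is closed by compactness of Grassmannians, and it misses $\X$. By \cite[Theorem 2.2]{EMM}, it is a finite, possibly empty, union of affine invariant submanifolds.

Summing the functions given by \cite[Proposition 2.13]{EMM}, we obtain a rotation invariant function $V\ge1$ on the complement of $\mathcal Z$ with three properties. Its sublevel sets are relatively compact in this complement. It changes by bounded factors under bounded elements of $SL(2,\R)$. Finally, there is $b_0$ such that for every $\epsilon>0$ and all large $t$,
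\begin{equation}\label{drift}
\A_tV\le\epsilon V+b_0.
\end{equation}
These properties imply $V\gtrsim\delta^{-c}$. Indeed, take $\epsilon=1/2$, so that $\A_t^nV\le2^{-n}V+2b_0$. If $\delta$ is small and $n\le c|\log\delta|$, then $V\ge3b_0$ on the ball of radius $nt$, whence $V\ge2^nb_0$ at its centre.

\begin{lemma}\label{decay}
Uniformly in $v$, we have $\A_tF\lesssim e^{-ct}V^{1/2}F$ on $\D$.
\end{lemma}

\begin{proof}
Put $\epsilon=1/(4+4b_0)$. By \eqref{drift}, there are $t_0$ and $V_*$ such that $\A_{t_0}V\le(1+b_0)V$ everywhere and $\A_{t_0}V\le\epsilon V$ where $V>V_*$. Lemma \ref{rigid} applies to every surface outside $\mathcal Z$ and each of its rigid subspaces of dimension $\dim U$. By compactness, $\A_{t_0}F\le(1-c)F$ where $V\le V_*$.

Let $y_n$ be the isotropic random walk from $z$ with steps of length $t_0$. Let $\nu_n$ count the $j<n$ with $V(y_j)\le V_*$. The sequences
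$$F(y_n)^2,\qquad(1-c)^{-\nu_n}F(y_n),\qquad\epsilon^{\nu_n-n}(1+b_0)^{-\nu_n}V(y_n)$$
are supermartingales. By the third, the event $\nu_n<n/2$ has probability at most $2^{-n}V(z)$. By the first two, the mean of $F(y_n)$ is then at most
$$\big((1-c)^{n/2}+2^{-n/2}V(z)^{1/2}\big)F(z).$$
Circle means of a superharmonic function decrease with the radius, so this also bounds $\A_tF(z)$ for $t\ge nt_0$.
\end{proof}

\subsection{Random rays.}

Let $\PP$ be normalized Lebesgue measure on $\partial\D$. Choose nested partitions $\F_n$ into arcs of length $\asymp e^{-2n}$, with $\F_0$ trivial. Let $z_n$ be the point at distance $n$ from $o$ in the direction of the midpoint of the arc. It is $\F_n$-measurable and lies at bounded distance from the time $n$ point of the ray. From now on a subscript $n$ means evaluation at $z_n$. This changes only the constants in Proposition \ref{prep}.

The conditional measure on an arc of $\F_n$ is at most a constant times the visual measure from $z_n$. Hence, for any positive $F$ that changes by bounded factors over bounded distances,
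\begin{equation}\label{cond}
\E[F(z_k)\mid\F_n]\lesssim\A_{k-n}F(z_n),\qquad k\ge n.
\end{equation}

Let $\mu_{n,k}$ be the norm of the identity map of $H^1/U^\perp$, from the norm at $z_n$ to the norm at $z_k$. Then $\mu_{n,k}\lesssim e^{k-n}$. By symplectic duality,
\begin{equation}\label{dual}
\|v\|_n\le\mu_{n,k}\|v\|_k\qquad(v\in U).
\end{equation}
We claim that, for $k\ge n$,
\begin{equation}\label{moments}
\E[V_k\mid\F_n]\lesssim1+V_ne^{-c(k-n)},\qquad\E[\mu_{n,k}^{3/2}\mid\F_n]\lesssim V_n^{1/8}e^{-c(k-n)}.
\end{equation}
The first bound follows by iterating \eqref{drift} and \eqref{cond}. For the second, apply Lemmas \ref{rigid} and \ref{decay} to an orthonormal basis at $z_n$. The conditional mean of $\mu_{n,k}^2$ is $O(1)$, and that of $\mu_{n,k}$ is $O(\min(1,V_n^{1/2}e^{-c(k-n)}))$. The Cauchy--Schwarz inequality now gives the claim.

The main quantity to be controlled is
$$W_k=\sum_{n\le k}K_n\mu_{n,k}.$$
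When $U$ is Lagrangian, we take $L=U$ and also put
$$\Theta_{n,k}=1+\|Y_n^{-1/2}(Z_k-Z_n)Y_n^{-1/2}\|.$$
By \eqref{hodge}, this bounds the norm at $z_n$ of the projection onto $U$ that is orthogonal at $z_k$.

\begin{lemma}\label{angle}
Let $U$ be Lagrangian. For $n\le j\le k$ and $t>0$,
$$\Theta_{n,k}\lesssim\sum_{i=n}^j\mu_{n,i}^2+\mu_{n,j}^2\Theta_{j,k},\qquad\PP(\Theta_{n,k}>t\mid\F_n)\lesssim\frac1t.$$
\end{lemma}

\begin{proof}
We have $\mu_{n,i}=\|Y_i^{1/2}Y_n^{-1/2}\|$. Also $\Theta_{i,i+1}\lesssim1$, since the norms at $z_i$ and $z_{i+1}$ are comparable. So the first bound is the triangle inequality.

For a real unit vector $\xi$, the holomorphic function
$$G=-i\,\xi^tY_n^{-1/2}(Z-\Re Z_n)Y_n^{-1/2}\xi$$
has positive real part, and $G(z_n)=1$. The positive harmonic function $\Re\frac G{G+t}$ equals $\frac1{1+t}$ at $z_n$ and is at least $\frac12$ where $|G|\ge t$. By Harnack's inequality, \eqref{cond} applies to it, so $\PP(|G(z_k)|\ge t\mid\F_n)\lesssim1/t$. Polarization in $\xi$ finishes the proof.
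\end{proof}

\subsection{Cylinders along a ray.}

Let $\phi_C$ be the angle at $z_n$ between the direction to the endpoint of the ray and the direction of fastest growth of $m_C$. Computing the holonomy of $C$ gives
\begin{equation}\label{horo}
\frac{m_C(z_{n+d})}{m_C(z_n)}\asymp\frac1{e^{-2d}+e^{2d}\phi_C^2}.
\end{equation}
In particular, along almost every ray, $m_C(z_k)$ is comparable to a multiple of $e^{-2|k-s|}$ for some $s$.

The number of cylinders with $m_C(z)\ge c$ is bounded in terms of $c$. Indeed, each has modulus greater than $1$ on a unit ball at bounded distance from $z$, and these balls overlap at most $3\rho-3$ times.

Let $n_C$ be the first $n\ge0$ with $m_C(z_n)>1$. At that time $m_C\lesssim1$. By \eqref{horo},
\begin{equation}\label{cusp}
\PP\big(\exists C:\ n_C=n,\ m_C(z_{n+d})>t\mid\F_n\big)\lesssim e^{-d}t^{-1/2}\,1_{\{e^{2d}\ge ct\}}.
\end{equation}
The sum of the right-hand side over $d$ is $O(1/t)$.

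For a pair $P=\{C,C'\}$ of nonparallel cylinders, let $\kappa_P(k)$ be the value of
$$(m_Cm_{C'})^{1/4}|\sin\angle(C,C')|$$
at $z_k$ if both are long there, and $0$ otherwise. Thus $K_k\lesssim\Lambda_k+\sum_P\kappa_P(k)$. Put $n_P=\max(n_C,n_{C'})$. Write the value of $|\sin\angle(C,C')|$ at time $n_P$ as $e^{-2d_P}$, and introduce the weights
$$q_P(k)=(1+|k-n_P-d_P|)^2.$$

\begin{lemma}\label{pairs}
We have
$$\E\Big[\sum_{P:\,n_P=n}\ \sum_kq_P(k)\kappa_P(k)W_k\Bigm|\F_n\Big]\lesssim m_n^{1/4}(W_n+\sqrt{m_n}).$$
\end{lemma}

\begin{proof}
Take any pair $P$ and any time $n$. Let $e^{-2d_*}$ and $\varrho$ be the values of $|\sin\angle(C,C')|$ and $(m_Cm_{C'})^{1/4}$ at $z_n$. Let $a^2$ and $b^2$ be the ratios \eqref{horo} for $C$ and $C'$. The cross product of the two holonomies is constant on $\D$, so
$$\kappa_P(n+d)\le\varrho\,e^{-2d_*}(ab)^{3/2}.$$
Since $\phi_C+\phi_{C'}\gtrsim e^{-2d_*}$, formula \eqref{horo} gives
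$$\min(a,b)\lesssim\min(e^d,e^{2d_*-d}),\qquad\max(a,b)\lesssim e^d,$$
and also $\E[\max(a,b)^{3/2}\mid\F_n]\lesssim e^{-d/2}$. Therefore
\begin{equation}\label{bump}
\kappa_P(n+d)\lesssim\varrho\,e^{d-|d-d_*|},\qquad\E[\kappa_P(n+d)\mid\F_n]\lesssim\varrho\,e^{-d-|d-d_*|}.
\end{equation}

If $n_P\le n$ and $\kappa_P(k)\ne0$ for some $k\ge n$, then both moduli are $\gtrsim1$ at $z_n$. So $P$ belongs to an $\F_n$-measurable list of bounded length. For these pairs $\varrho\le\sqrt{m_n}$, and $\varrho\lesssim m_n^{1/4}$ if $n_P=n$. Apply the first bound in \eqref{bump} to each pair at time $\max(n,n_P)$. Since $m_j\lesssim e^{2(j-n)}m_n$, we obtain
$$\sum_{i>n}K_ie^{n-i}\lesssim\Lambda_n+\sqrt{m_n}+\sum_{j>n}e^{n-j}m_j^{1/4}\lesssim\Lambda_n+\sqrt{m_n}.$$
Hence $W_{n+d}\lesssim e^d(W_n+\sqrt{m_n})$. Multiply this by the second bound in \eqref{bump} and by $q_P(n+d)$, and sum over $d$.
\end{proof}

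\section{A Law of Large Numbers Along Almost Every Ray.}

\subsection{Formulation and localization.}

When $U$ is Lagrangian, put $\Theta_k=\limsup_{j\to\infty}\Theta_{k,j}$.

\begin{proposition}\label{lln}
Almost surely, $\sum_{k\le N}(W_k+\sqrt{m_k})=O(N)$. If $U$ is Lagrangian and $\psi$ is positive and nondecreasing with $\sum1/\psi(n)<\infty$, then almost surely
$$\sum_{k\le N}\big(\Lambda_k^2+m_k+K_kW_k\Theta_k\big)=o\big(N\psi(\log N)\big).$$
\end{proposition}

Let $N$ be a large power of $2$. Let $\G_k\in\F_k$ be the event that
$$V_j\le N^3\quad\text{and}\quad\mu_{n,j}\le N^3e^{-c(j-n)}\qquad\text{for all }n\le j\le k.$$
For small $c$, \eqref{moments} shows that $\G_{2N}$ fails with probability $O(N^{-2})$. So almost surely it holds for all large $N$. In particular, with constants depending on the ray,
\begin{equation}\label{crude}
\delta_k^{-1},\ m_k,\ K_k,\ W_k\lesssim(1+k)^{O(1)},\qquad\mu_{n,k}\lesssim(1+k)^3e^{-c(k-n)}.
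\end{equation}

For the rest of this section, redefine $\Lambda_k,m_k,K_k,W_k$ and $\kappa_P(k)$ to be zero off $\G_k$. Put $\ell=\lceil A\log N\rceil$, with $A$ a large constant. On $\G_k$, the terms of $W_k$ with $n<k-\ell$ sum to at most $1$. Also, every cylinder that is long at time $k$ has $n_C\ge k-\ell$. Otherwise its modulus would be $\gtrsim e^\ell$ at an intermediate time, which $\G_k$ excludes.

Consider a block $J=[i\ell,(i+1)\ell)$, and put
$$k_0=\max(0,(i-3)\ell),\qquad k_1=(i+2)\ell.$$
Write $\PP'$ and $\E'$ for conditioning on $\F_{k_0}$. For $n\ge(i-2)\ell$, \eqref{moments} and \eqref{cusp} give
\begin{equation}\label{tail}
\E'[V_n1_{\G_n}]\lesssim1,\qquad\PP'(m_n>t)\lesssim1/t.
\end{equation}
So $\Lambda_n$ has bounded moments of all orders, and $K_n$ has bounded moments of all orders below $2$. By \eqref{moments} and H\"older's inequality,
$$\E'(K_n\mu_{n,k})^{3/2}\lesssim e^{-c(k-n)}\E'[K_n^{3/2}V_n^{1/8}]\lesssim e^{-c(k-n)}.$$
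Summing over $k-\ell\le n\le k$, we obtain
\begin{equation}\label{Wmom}
\E'W_k^{3/2}\lesssim1\qquad\text{for }k\ge(i-1)\ell.
\end{equation}
Lemma \ref{pairs} and H\"older's inequality now yield
\begin{equation}\label{source}
\E'\sum_{k\in J}\Big(K_k+\sum_Pq_P(k)\kappa_P(k)\Big)W_k\lesssim\ell.
\end{equation}

\subsection{The tail of a block.}

In general, a sum of $\ell$ variables with tails $1/t$ is only known to have tail $O(\ell\log\ell/t)$. The exact criterion in Theorem \ref{main} requires removing the logarithm.

\begin{lemma}\label{block}
Let $U$ be Lagrangian, and put $B=\sum_{k\in J}(\Lambda_k^2+m_k+K_kW_k\Theta_{k,k_1})$. Then $\PP'(B>t)\lesssim\ell/t$ for $t\ge\sqrt N$.
\end{lemma}

\begin{proof}
It suffices to show that, for $t\gtrsim\sqrt N$, we have $B\lesssim t$ outside an event of probability $O(\ell/t)$. Call a cylinder \emph{deep} if its modulus exceeds $N^{1/10}$ at some time in $J$. Its modulus then exceeds $1$ for the next $c\log N$ steps. As $\ell\asymp\log N$, there are only boundedly many deep cylinders.

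\emph{The terms $\Lambda_k^2+m_k$.} The $\Lambda_k^2$, and those $m_k$ that are at most $t^{0.9}$, sum to $O(t)$. The other $m_k$ are moduli of deep cylinders, so by \eqref{horo} their sum is $O(\max_Jm_k)$. Now apply \eqref{tail}.

\emph{The terms with $K_kW_k>t^{0.9}$.} By \eqref{Wmom}, outside an event of probability $O(\ell t^{-1.05})$, we have $W_k\le t^{0.7}$ throughout $J$. Then $K_k>t^{0.2}$, while $\Lambda_k\lesssim\log N$. So $K_k\lesssim\kappa_P(k)$ for a pair $P$ of deep cylinders. There are boundedly many such pairs, and $\sum_k1/q_P(k)\lesssim1$. Hence, if these terms sum to more than $t$, then
$$q_P(k)\kappa_P(k)W_k\Theta_{k,k_1}\ge ct$$
for some $P$ and some $k\in J$. By Lemma \ref{angle} and \eqref{source}, this has probability $O(\ell/t)$.

\emph{The remaining terms.} Let $G_k=K_kW_k$ if $k\in J$ and $K_kW_k\le t^{0.9}$, and $G_k=0$ otherwise. Put $\Gamma_j=\sum_{k\le j}G_k\mu_{k,j}^2$. We claim that
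\begin{equation}\label{max}
\PP'\big(\sup_j\Gamma_j>t'\big)\lesssim\ell/t'\qquad\text{for all }t'>0.
\end{equation}
On an arc $I\in\F_k$, we have $\mu_{k,j}^2\le h_I(z_j)$, where $h_I={\rm tr}(Y_k^{-1}Y)$ is positive and harmonic and $h_I(z_k)=\rho$. Restrict the boundary measure of $h_I$ to the tripled arc $3I$, and let $h'_I$ be the Poisson integral of this restriction. The form of the Poisson kernel gives
$$h'_I(o)\lesssim\PP(I),\qquad(h_I-h'_I)(z_j)\lesssim1\quad\text{on $I$, for }j\ge k.$$
Let $I_0\in\F_{k_0}$ be the arc on which we condition. Put $h=\sum_k\sum_IG_k|_I\,h'_I$, summing over the arcs $I\in\F_k$ inside $I_0$. Then $\Gamma_j\lesssim h(z_j)+\sum_kG_k$, and $h(o)\lesssim\ell\,\PP(I_0)$ by \eqref{source}. So \eqref{max} follows from Markov's inequality and the weak-type bound for the nontangential maximal function of a positive harmonic function.

Take $t'=t/\ell^2$. Let $\tau$ be the first $j\le k_1$ with $\Gamma_j>t'$, or $k_1$ if there is none. Since $\Gamma_{j+1}\lesssim\Gamma_j+t^{0.9}$, we have $\Gamma_\tau\lesssim t'$. By Lemma \ref{angle},
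$$\sum_{k\le\tau}G_k\Theta_{k,k_1}\lesssim\sum_{j\le\tau}\Gamma_j+\Gamma_\tau\Theta_{\tau,k_1}\lesssim\ell t'+t'\Theta_{\tau,k_1}.$$
As $\tau$ is a stopping time and $\Theta_{k_1,k_1}=1$, the same lemma and \eqref{max} give
$$\PP'(t'\Theta_{\tau,k_1}>t)\lesssim\PP'(\tau<k_1)\,t'/t\lesssim\ell/t.$$
Finally, suppose the terms with $k>\tau$ sum to more than $t$. Then $\Theta_{k,k_1}>t^{0.1}/\ell$ for some $k\in J$ with $k>\tau$. The probability of this is
$$\lesssim\PP'(\tau<k_1)\,\ell^2t^{-0.1}\lesssim\ell^5t^{-1.1}\lesssim\ell/t.\qedhere$$
\end{proof}

\subsection{Proof of Proposition \ref{lln}.}

Cover $[0,N]$ by $O(N/\ell)$ blocks. Let $B_i\ge0$ be an $\F_{k_1}$-measurable variable attached to the $i$th block, and put $\tilde B_i=\min(B_i,\lambda)$. In each residue class of $i$ modulo $5$, the variables $\tilde B_i-\E'\tilde B_i$ are martingale differences. Since also $\PP(B_i>\lambda)\le\lambda^{-2}\E\tilde B_i^2$, Chebyshev's inequality gives
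\begin{equation}\label{cheb}
\PP\Big(\sum B_i>\sum\E'\tilde B_i+\lambda\Big)\lesssim\lambda^{-2}\sum\E\tilde B_i^2.
\end{equation}

First take $B_i=\sum_J(W_k+\sqrt{m_k})$ and $\lambda=N$. By \eqref{tail} and \eqref{Wmom}, we have $\E'B_i\lesssim\ell$ and $\E\tilde B_i^2\lesssim N^{1/2}\ell^{3/2}$. The right-hand side of \eqref{cheb} is $O(\sqrt{\ell/N})$, which is summable over $N=2^j$. The Borel--Cantelli lemma gives the first claim.

For the second, take $B_i$ as in Lemma \ref{block}. For $N=2^j$ and fixed $\epsilon>0$, put
$$\lambda=\epsilon N\min(\psi(j/2),j^2).$$
By Lemma \ref{angle}, \eqref{tail} and \eqref{source}, we have $\E'\tilde B_i\lesssim\ell\log\lambda$. Monotonicity and summability imply $\psi(j)/j\to\infty$, so $\sum\E'\tilde B_i=o(\lambda)$. By Lemma \ref{block}, $\E\tilde B_i^2\lesssim\ell\lambda$. The right-hand side of \eqref{cheb} is therefore $O(N/\lambda)$, which is summable in $j$. Thus almost surely $\sum B_i\le2\lambda$ for large $j$.

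Finally, Lemma \ref{angle} and \eqref{crude} give $\Theta_k\lesssim\Theta_{k,k_1}+\sum_{n\ge k_1}\mu_{k,n}^2\lesssim\Theta_{k,k_1}$ for $k\in J$ and large $N$. Since $\epsilon$ is arbitrary and $j/2\le\log2^{j-1}$ for large $j$, the second claim follows. \qed

\section{Proof of the Approximation Theorems.}

Fix a typical ray, and write $\X$ for the correspondingly rotated surface. Constants may now depend on the ray. By \eqref{crude}, for large $N$, Proposition \ref{prep} applies with final time $2N$ to all vertical arcs of length at most $e^N$.

\subsection{The upper bounds.}

Let $\|f\|\le1$, and let $v_n$ be the classes from Proposition \ref{prep}. Let $p_n$ be the orthogonal projection onto $U$ at time $n$, and put $\overline W_n=\sum_{k\le n}W_k$.

Summing the increments of $v_n$, we see that its norm in $H^1/U^\perp$ at time $n$ is $O(W_n)$. Project $v_n$ orthogonally onto $U^\perp$ at time $n$, and take the class of the result in $U^\perp/U$. From time $n$ to time $n+1$ this class changes by $O(W_n)$. As the norm on $U^\perp/U$ is constant, we get $\|v_n-p_nv_n\|_n\lesssim\overline W_n$. Hence
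$$\|p_{n+1}v_{n+1}-p_nv_n\|_n=\|p_{n+1}(v_{n+1}-p_nv_n)\|_n\lesssim\overline W_n.$$
By \eqref{dual} and \eqref{crude}, the limit $\Xi f=\lim p_nv_n$ exists and defines a bounded linear map, and
$$\|v_n-\Xi f\|_n\lesssim\sum_{k\ge n}\mu_{n,k}\overline W_k.$$
Substitute this into Proposition \ref{prep}. By \eqref{crude}, the terms with $k>4N$ sum to $O(1)$. So Proposition \ref{lln} gives
\begin{equation}\label{up2}
\RR(e^N)\lesssim\sum_{k\le4N}\big(\Lambda_k^2+m_k+W_k\overline W_k\big)\lesssim N^2.
\end{equation}
In particular, $\Xi$ is approximating.

The same argument applies to a constant sequence $v_n=v$, with the summable sequence $\mu_{0,n}\|v\|_0$ in place of $W_n$. It shows that $p=\lim p_n$ exists, and that
\begin{equation}\label{central}
\|v-pv\|_n\lesssim\|v\|_0\sum_{k\ge n}\mu_{n,k}.
\end{equation}

By \cite[Theorem 1.2]{CE}, the growth rates of cohomology classes along almost every ray are the exponents of $\X$. If $U$ is Lagrangian, its nonzero vectors grow exponentially, so $\rho$ exponents are positive and none is zero. Otherwise, take $v\in U^\perp\setminus U$. The norms $\|v-pv\|_n$ are bounded below by rigidity and grow at most polynomially by \eqref{central}, so zero is an exponent. Thus \emph{$U$ is Lagrangian exactly when all exponents are nonzero.}

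In that case, $\|p\|_k\le\Theta_k$, which grows at most polynomially. So $\Xi f=\lim pv_n$, and
$$v_n-\Xi f=(1-p)v_n-\sum_{k\ge n}p(v_{k+1}-v_k).$$
The first term depends only on $v_n$ modulo $U=U^\perp$. Therefore
$$\|v_n-\Xi f\|_n\lesssim\Theta_nW_n+\sum_{k\ge n}\mu_{n,k}\Theta_kK_k.$$
Let $\sum1/\psi(n)<\infty$. Proposition \ref{prep}, and Proposition \ref{lln} applied to $\psi(\cdot/2)$, give
\begin{equation}\label{up1}
\RR(e^N)\lesssim\sum_{k\le4N}\big(\Lambda_k^2+m_k+K_kW_k\Theta_k\big)=o\big(N\psi(\log(N-1))\big).
\end{equation}
This is statement 1 for our map $\Xi$.

\subsection{Return loops and the choice of the approximating map.}

\begin{lemma}\label{loops}
There are $\epsilon>0$ and a set of times $\mathcal S$, meeting $[N,2N]$ in measure $\gtrsim N$ for large $N$, such that the surfaces ${\bf g}_s\X$, $s\in\mathcal S$, lie in a compact set and have the following property.

For every $v\in H^1$ there is a homology class $\sigma$ with $|\langle\sigma,v\rangle|\ge\epsilon\|v\|_s$, and a set of area at least $\epsilon$, each point of which is the starting point of a loop in the class $\sigma$. On ${\bf g}_s\X$, this loop consists of a vertical arc of length at most $1/\epsilon$ followed by a horizontal arc of length at most $1$, and it stays at distance at least $\epsilon$ from $\Sigma$.
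\end{lemma}

\begin{proof}
Take a surface in the orbit closure without vertical saddle connections, and a short horizontal interval on it. The first return arcs, closed up inside the interval, span $H_1(M,\R)$. Choose a finite spanning family of these loops. They persist under small changes of the starting point and of the surface, so the property holds on a nonempty relatively compact open subset of the orbit closure. By \cite[Theorem 1.1]{CE}, almost every ray equidistributes in the orbit closure.
\end{proof}

\begin{lemma}\label{unique}
The integrals of $\eta(v)$ over vertical arcs of length at most $T$ are $O(T^\varepsilon)$ for all $\varepsilon>0$ if and only if $pv=0$. In that case they are $O(\|v\|_0\log T)$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{prep} to $f=0$ and the class $v-pv$. By homogeneity, the terms $\Lambda_n^2+m_n$ can be dropped. By \eqref{central} and Proposition \ref{lln}, the integrals of $\eta(v-pv)$ are then $O(\|v\|_0\log T)$. If $pv\ne0$, then $\|pv\|_s$ grows exponentially, and Lemma \ref{loops} gives arcs of length $O(e^s)$ on which the integral of $\eta(pv)$ has size $\gtrsim e^{cs}$.
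\end{proof}

By Lemma \ref{unique}, the remainders of two approximating maps differ by $O(\log T)$. Hence \eqref{up2} and \eqref{up1} hold for all of them. From now on, $\Xi$ is any approximating map.

\subsection{The lower bound in the divergent case.}

We use Khinchin's theorem for cylinders, due to Marchese, Trevi\~no and Weil \cite[Theorems 1.7, 1.9 and 6.1]{MTW}. It provides $a>0$, depending on the stratum, with the following property. If $l\varphi(l)$ decreases and $\sum l\varphi(l)=\infty$, then almost every direction makes an angle less than $\varphi(w_C)$ with infinitely many cylinders $C$ of area at least $a$.

Let $\sum1/\psi(n)=\infty$, and let $A\ge1$ be an integer. For large $l$, put
$$\Psi(l)=\log l\cdot\psi(1+\log\log l),\qquad\varphi(l)=\frac1{Al^2\Psi(l)}.$$
Take a cylinder $C$ given by the theorem, with large circumference $w$. Its height $H$ lies in $[a/w,1/w]$. At time $\frac12\log(Aw^2\Psi(w))$ its modulus is $\gtrsim A\Psi(w)$, so \eqref{crude} implies $A\Psi(w)\le w$ for large $w$. Thus $T=aAw\Psi(w)/10$ satisfies
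$$\log T\,\psi(\log\log T)\le2\Psi(w).$$

A vertical arc of length $T$ moves across $C$ by at most $H/10$. Choose such an arc $\gamma\subset C$ within $H/5$ of the boundary, and a horizontal translate $\gamma'$ within $H/10$ of the middle. For the $1$-Lipschitz function $f={\rm dist}(\cdot,M\setminus C)$,
$$\int_{\gamma'}f\,dy-\int_\gamma f\,dy\ge TH/5\gtrsim A\Psi(w).$$
The integrals of $\eta(\Xi f)$ over $\gamma$ and $\gamma'$ differ by integrals over two short horizontal arcs, and so by $O(1)$. Since $A$ is arbitrary, the upper limit in statement 2 is infinite, even with $f$ restricted to the unit ball of the space of Lipschitz functions. The Banach--Steinhaus theorem then gives a single Lipschitz function.

\subsection{The lower bound in the presence of zero exponents.}

Take $\xi\in U^\perp\setminus U$ with $p\xi=0$, and put $\xi_s=\xi-p_{\lfloor s\rfloor}\xi$. By rigidity, $\|\xi\|_s\gtrsim1$ and $\|\xi_s\|_s\lesssim1$. By \eqref{dual} and \eqref{central}, $\|\xi_s-\xi\|_0$ decays exponentially. Let $T$ be large, and put $N=\frac1{10}\log T$.

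\emph{The arc.} Choose $\gtrsim N$ times in $\mathcal S\cap[3N,6N]$, separated by a constant $D$ with $\sum_{j\ge1}e^{-jD}<\epsilon$. Apply Lemma \ref{loops} to $\xi$ at each of them. Some point lies in a fraction at least $\epsilon$ of the resulting sets. So we can keep $\gtrsim N$ times $s_1>s_2>\dots$ whose loops $\sigma_i$ start at one point and whose periods $\langle\sigma_i,\xi\rangle$ have one sign.

Translate the loops horizontally in turn, so that each vertical arc starts where the previous one ends. On ${\bf g}_{s_i}\X$, the loop $\sigma_i$ moves by at most $\sum_{j<i}e^{s_i-s_j}<\epsilon$, so it meets no zero. The sum $\sigma$ of the translated loops consists of a single vertical arc $\gamma$ of length at most $T$ and of horizontal arcs of total length $O(e^{-3N})$. By construction, $|\langle\sigma,\xi\rangle|\gtrsim N$.

\emph{The function.} Choose a $1$-separated set $\mathcal S'\subset\mathcal S\cap[N,2N]$ with $\gtrsim N$ elements. For $s\in\mathcal S'$, represent $\xi_s$ by a smooth closed form $\beta_s$ that vanishes near $\Sigma$ and is $O(1)$ in the flat metric of ${\bf g}_s\X$. This is possible by compactness. Let $f_s\,dy$ be the vertical component of $\beta_s$, and put $f=\sum f_s$.

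We have $|f_s|\lesssim e^{-s}$. Let $\Pi$ be an admissible rectangle of width $x$ and height $y$. Since $\beta_s$ is closed, we may estimate using either pair of sides:
$$\Big|\int_{\partial\Pi}f_s\,dy\Big|\lesssim\min(ye^{-s},xe^s).$$
The sum over $s$ is $O(\sqrt{xy})$, and $xy\le1$. Thus $\|f\|\lesssim1$.

\emph{The remainder.} The class $v=\Xi f-\sum_s(\xi_s-\xi)$ has bounded norm. Its integrals over vertical arcs grow subpolynomially, because $\Xi$ is approximating, each $\beta_s-\eta(\xi_s)$ has a bounded primitive, and $p\xi=0$. By Lemma \ref{unique}, $\int_\gamma\eta(v)=O(N)$. Consequently,
$$\int_\gamma\eta(\Xi f)=\sum_s\langle\sigma,\xi_s-\xi\rangle+O(N),\qquad\int_\gamma f\,dy=\sum_s\langle\sigma,\xi_s\rangle+O(N).$$
The difference is $\#\mathcal S'\,\langle\sigma,\xi\rangle+O(N)$, so $\RR(T)\gtrsim N^2$. Together with \eqref{up2}, this gives statement 3, and Theorem \ref{main} is proved. \qed

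\subsection{Proof of Theorem \ref{cocycles}.}

By \cite{EM}, $\mathbb P$ is the canonical measure on the orbit closure of $\mathbb P$-almost every point. It is rotation invariant, so by Fubini's theorem the conclusions of Theorem \ref{main} hold for $\mathbb P$-almost every $\X$.

The measure $\mathbb P$ is ergodic for ${\bf g}_s$, so the results of \cite{B} apply. The map $f\mapsto\Phi_f^+$ is bounded and linear, and the values of $\Phi_f^+$ on closed curves made of horizontal and vertical arcs define a class $\Xi f\in H^1$. Close up a vertical arc $\gamma$ by boundedly many segments of bounded length. The contributions of these segments to $\Phi_f^+$ and to the integral of $\eta(\Xi f)$ are $O(\|f\|)$, whence
$$\Phi_f^+(\gamma)=\int_\gamma\eta(\Xi f)+O(\|f\|).$$
By \cite[Theorem 1]{B}, the map $\Xi$ is therefore approximating. Its remainder differs by $O(1)$ from the one in Theorem \ref{cocycles}, so Theorem \ref{main} gives the result. \qed

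\end{document}
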